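\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\al\alpha
\let\gm\gamma
\let\si\sigma
\let\om\omega
\let\La\Lambda
\let\phi\varphi
\let\ox\otimes
\let\ov\overline
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hR}{\widehat R}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\qC}{q\text{-}\mathrm{Conn}}

\begin{document}

\title[Coordinate Independence of $q$-Connections]
{Root-of-Unity Limits and Coordinate Independence of $q$-Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

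\begin{abstract}
Scholze conjectured that the category of modules with flat
$q$-connection over a smooth $\Z$-algebra does not depend on the
\'etale coordinates used to define it. We prove that the categories
attached to any two coordinate systems are equivalent. Over $\Z[1/2]$
we construct canonical tensor equivalences, together with pullback
functors for all ring homomorphisms. The algebras are not $p$-adically
completed and the connections are not assumed nilpotent.

We also prove that the functorial statement fails over $\Z$: pullback
along monomial maps cannot be extended to a system of exact tensor
functors for all maps of affine spaces. Both the construction and the
obstruction come from the $m$-step transport at a primitive $m$-th root
of unity and its compatibility with the power map.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We study how modules with $q$-connection depend on the choice of
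coordinates. Put $h=q-1$, and let $R$ be a smooth $\Z$-algebra with
\'etale coordinates $T=(T_1,\ldots,T_d)$. The dilation
$T_i\mapsto qT_i$ extends to an automorphism $\gm_i$ of $R[[h]]$, and
$\nabla_i=(\gm_i-1)/(hT_i)$ deforms $\partial/\partial T_i$. Finite
projective $R[[h]]$-modules with a flat $q$-connection form a tensor
category $\qC(R,T)$. Its definition is not invariant even under
$T\mapsto T+1$. Scholze \cite[Conjecture~7.5]{S17} conjectured that the
category is nevertheless independent of $T$, up to canonical
equivalence, so that it makes sense on every smooth scheme.

Over $\Q$ this follows from Taylor's formula, and the difficulty lies
in the denominators. The analogous conjecture for the $q$-de Rham
complex of the trivial connection was proved $p$-adically by Bhatt and
Scholze \cite[Section~16]{BS22}; see \cite{W25} for the passage to
$\Z$. Pridham \cite{P19} obtained weakened forms of both conjectures by
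means of $\La$-rings. For the categories, the closest result is that of
Chatzistamatiou \cite{C20}, who relates quasi-nilpotent
$q$-connections on the $p$-adic completion of $R$ to $q$-crystals; see
also \cite{GLQ20,MT20}. Nilpotence is a serious restriction: at every
prime it excludes the equation $\nabla e=e$ of the $q$-exponential.
Sheared prismatization (see \cite{D25}) is designed to remove such
conditions from the $p$-adic theory. We do not use it, and we know of
no earlier solution of the conjecture without a nilpotence hypothesis.

Our first result, Theorem~\ref{thm:main}, proves the conjecture over
$\Z[1/2]$ in a functorial form. To every ring homomorphism
$f:R\to R'$, with arbitrary coordinates on both sides, it attaches an
exact tensor functor
\[
 f^*:\qC(R,T)\longrightarrow\qC(R',T'),\qquad g^*f^*\simeq(gf)^*.
\]
Modulo $h$ this is the usual pullback of connections. If $f$ sends
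coordinates to monomials, it is the evident pullback of
$q$-connections. The case $f=\id$ gives the canonical equivalences.

Over $\Z$ the answer has two parts. By Theorem~\ref{thm:Z}, the
categories $\qC(R,T)$ and $\qC(R,T')$ are still equivalent, by an
equivalence that is the identity modulo $h$ and preserves $q$-de Rham
cohomology. But Theorem~\ref{thm:two} shows that the functorial
statement is false over $\Z$, already for affine spaces. Thus the
conjecture is true if it asks only for an equivalence. If
``canonical'' is given the meaning of Theorem~\ref{thm:main}, it is
true away from the prime $2$ and false at $2$. We do not decide the
readings that lie between these two at the prime $2$.

The method comes from Varchenko's work \cite{V26} on trigonometric qKZ
connections. He shows, by cyclotomic averaging, that near a primitive
$m$th root of unity the $m$-step transport gives the pullback of the
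classical limit under $z\mapsto z^m$, compatibly with multiplication
of the orders $m$. The $m$-step transport was also studied in
\cite{KoS24,TV26}. We turn this property into a definition. A
deformation of a change of variables $f$ is \emph{admissible} if, near
every root of unity of prime power order $m$, it performs the same
change of variables $f$ on the $m$th powers of the coordinates.
Admissible operators can be composed, which gives functoriality.

The main point is to find an admissible operator whose coefficient at
each power of $h$ has finite order, since only such operators act on
connections that are not nilpotent. We construct its generating
series from prescribed poles. The construction involves a sum
$\sum_r p^{-r}\phi^r(B)$, where $\phi(q)=q^p$ and $B$ is divisible by
$h^{p-1}$. This sum converges $p$-adically for odd $p$. Its divergence
at $p=2$ is the source of Theorem~\ref{thm:two}.

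Several ingredients are known in other settings. Integral series whose
logarithms have simple poles at roots of unity occur in \cite{KS11},
and their gluing by Frobenius lifts underlies \cite{GSWZ24}.
Lemma~\ref{lem:interp} is a form of the comparison map for $q$-Witt
vectors \cite{W24}. The series that we use at $p=2$ is modeled on the
$\La$-ring formulas of \cite{P19}. A nilpotence condition on $\phi/p$
plays a similar role in \cite{L14}.

Section~\ref{sec:conn} sets up $q$-connections and differential
operators. Section~\ref{sec:limits} characterizes admissible operators
by their poles, and Section~\ref{sec:exp} constructs them.
Section~\ref{sec:indep} contains the two independence theorems, and
Section~\ref{sec:two} the obstruction at $2$.

\section{\texorpdfstring{$q$}{q}-connections and differential operators}
\label{sec:conn}

\subsection{Framed algebras and \texorpdfstring{$q$}{q}-connections}
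\label{subsec:framed}

Set $\La=\Z[[h]]$, $[n]=(q^n-1)/(q-1)$, and $[n]!=[1]\cdots[n]$. Let
$\Phi_m\in\Z[q]$ be the $m$th cyclotomic polynomial. For a multi-index
$\al$, put $[\al]!=\prod_i[\al_i]!$ and
$\lfloor\al/m\rfloor=\sum_i\lfloor\al_i/m\rfloor$. Then
$[\al]!=\prod_{m\ge2}\Phi_m^{\lfloor\al/m\rfloor}$.

A \emph{framed algebra} is a ring $R$ with an \'etale homomorphism
$\Z[T_1,\ldots,T_d]\to R$. It is noetherian, flat over $\Z[T]$, and
preserved by the operators $\partial^{[\al]}=\partial^\al/\al!$. We
write $R_\Q=R\ox\Q$. \'Etaleness has the following consequence.

\smallskip
\noindent(U) \emph{Two homomorphisms from $R$ to an $I$-adically
separated ring are equal if they agree on the $T_i$ and agree modulo
$I$.}
\smallskip

On $R[[h]]$ define
\[
 \gm_i=\sum_{n\ge0}(hT_i)^n\partial_i^{[n]},\qquad
 \nabla_i=\frac{\gm_i-1}{hT_i}.
\]
A \emph{$q$-connection} is a finite projective $R[[h]]$-module $M$
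with commuting $\La$-linear maps $\nabla_i:M\to M$ such that
\begin{equation}\label{eq:leibniz}
 \nabla_i(ax)=\gm_i(a)\nabla_i(x)+\nabla_i(a)x .
\end{equation}
Equivalently, $M$ carries commuting $\gm_i$-semilinear maps
$\gm_i=1+hT_i\nabla_i$ that are the identity modulo $hT_i$. These
modules form the category $\qC(R,T)$. On a tensor product the $\gm_i$
act diagonally, and the unit object is $\mc O=R[[h]]$. Exactness
refers to the underlying modules. A tensor functor means a symmetric
monoidal functor.

A homomorphism $f:R\to R'$ of framed algebras is any ring
homomorphism. We call it \emph{monomial} if each $f(T_i)$ is either a
monomial $\prod_j(T'_j)^{e_{ij}}$ with $e_{ij}\ge0$, or zero; in the
second case put $e_{ij}=0$. By (U),
\begin{equation}\label{eq:monomial}
 \gm'_j\circ f=f\circ\prod_i\gm_i^{e_{ij}}.
\end{equation}
Hence $R'[[h]]\ox_{R[[h]]}M$, with the maps
$\gm'_j\ox\prod_i\gm_i^{e_{ij}}$, is a $q$-connection. We call it the
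\emph{monomial pullback} of $M$.

\subsection{Differential operators and their generating series}

For a homomorphism $f:R\to R'$, let $\Diff_f$ be the set of finite
sums $D=\sum a_\al f\partial^{[\al]}$ with $a_\al\in R'$. These are
Grothendieck's differential operators from $R$ to $R'$. They do not
depend on the framings and can be composed. The coefficients are
recovered from the values on monomials:
\begin{equation}\label{eq:coeff}
 a_\al=\sum_{\beta\le\al}\binom{\al}{\beta}(-f(T))^{\al-\beta}D(T^\beta).
\end{equation}
Put $\mc D_f=\Diff_f[[h]]$. Its elements are $\La$-linear maps
$R[[h]]\to R'[[h]]$. The operator $\nabla^{[\al]}=\nabla^\al/[\al]!$
sends $T^n$ to a $q$-binomial coefficient times $T^{n-\al}$. By
\eqref{eq:coeff} it lies in $\mc D_{\id}$, and it reduces to
$\partial^{[\al]}$ modulo $h$.

For $u\in\mc D_f$ with $u\equiv f\bmod h$, set
\[
 \mc M(u)=\Bigl\{\sum_\al b_\al u\nabla^\al:\
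 b_\al\in R'[[h]],\ b_\al\to0\ h\text{-adically}\Bigr\}.
\]
By \eqref{eq:leibniz}, $\mc A=\mc M(\id)$ is a ring, and a
$q$-connection is the same as an $\mc A$-module that is finite
projective over $R[[h]]$. The quotient
$\mc A/h\mc A=D_R=\bigoplus_\al R\,\partial^\al$ is generated by $R$
and its derivations, so it does not depend on the framing.

The $q$-exponential is
\begin{equation}\label{eq:E}
 E(x)=\sum_{n\ge0}\frac{x^n}{[n]!}
 =\exp\sum_{k\ge1}\frac{(1-q)^kx^k}{k(1-q^k)}.
\end{equation}
Write $E(\xi T)=\prod_iE(\xi_iT_i)$. The \emph{generating series} of
$D\in\mc D_f$ is
\[
 G_D(\xi)=D\bigl(E(\xi T)\bigr)=\sum_nD(T^n)\frac{\xi^n}{[n]!}.
\]
If $\nabla_{\xi_i}$ denotes the $q$-derivative in $\xi_i$, then
\begin{equation}\label{eq:rules}
 G_{D\nabla_i}=\xi_iG_D,\qquad G_{DT_i}=\nabla_{\xi_i}G_D,\qquad
 G_{\nabla'_jD}=\nabla'_jG_D .
\end{equation}

\subsection{Regularity at a root of unity}

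Fix a prime $p$. Let $\hR$ be the $p$-adic completion of $R$, and put
$A=\hR[[h]]$; for $R'$ we write $\hR'$ and $A'$. These rings are zero
if $p$ is invertible. The ring $A$ is noetherian and $(p,h)$-adically
complete, so its ideals are closed. Let $\phi$ be the Frobenius lift
on $\hR$ with $\phi(T_i)=T_i^p$, extended to $A$ by $\phi(q)=q^p$.

Let $m=p^r>1$. Then $\phi^r$ is the power map $T\mapsto T^m$. By
Weierstrass division, $A/\Phi_mA=\hR\ox\Z[\zeta_m]$. This ring is
torsion-free, so a polynomial $g\in\Z[q]$ not divisible by $\Phi_m$ is
a nonzerodivisor on it. We call an element of $\hR[1/p]((h))$
\emph{regular at $m$} if it equals $a/g$ with $a\in A$ and such a $g$.
The regular elements form a $\Q$-algebra. An element $a\in A$ lies in
$\Phi_m^kA$ if and only if $a/\Phi_m^k$ is regular. A series in $\xi$
is regular if all its coefficients are.

\begin{lem}\label{lem:regular}
Let $u,D\in\mc D_f$ and $u\equiv f\bmod h$. Then $D\in\mc M(u)$ if and
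only if $G_D/G_u$ is regular at every prime power.
\end{lem}

\begin{proof}
Since $u\nabla^{[\al]}\equiv f\partial^{[\al]}\bmod h$, we can write
$D=\sum a_\al u\nabla^{[\al]}$ uniquely, with $a_\al\in R'[[h]]$
tending to zero. Then $G_D/G_u=\sum a_\al\xi^\al/[\al]!$. Division by
$[\al]!$ does not change the order in $h$. So it suffices to show that
$[\al]!$ divides $a_\al$ if the quotient is regular at all prime
powers.

If $m\ge2$ is not a prime power, then $\Phi_m(1)=1$ and $\Phi_m$ is a
unit of $\La$. Let $F_p=\prod_{r\ge1}\Phi_{p^r}^{\lfloor\al/p^r\rfloor}$.
Each factor of $F_p$ divides $a_\al$ in $A'$ and is a nonzerodivisor
modulo each of the others. Hence $F_p$ divides $a_\al$ in $A'$. The
rings $R'[[h]]/F_p$ and $A'/F_p$ coincide, because both are
$h$-adically complete and $(F_p,h^n)$ contains a power of $p$. Thus
$F_p$ divides $a_\al$ in $R'[[h]]$. Finally, the $F_p$ are pairwise
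comaximal in $\La$, since their constant terms are coprime.
\end{proof}

\section{Root-of-unity limits of differential operators}
\label{sec:limits}

\subsection{Admissible operators}

Let $m=p^r>1$. An operator $D\in\mc D_f$ extends by continuity to a
map $A\to A'$. For $a\in\hR$, put
\[
 C_aD=D\circ\phi^r(a)-\phi^r(f(a))\circ D,
\]
where the first $\phi$ belongs to $R$ and the second to $R'$. The
operations $C_a$ commute with each other. We call $D$
\emph{$m$-admissible} if
\[
 (C_{a_1}\cdots C_{a_k}D)(A)\subset\Phi_m^kA'
 \qquad\text{for all }k\text{ and all }a_1,\ldots,a_k\in\hR .
\]
We call $D$ \emph{admissible} if this holds for all prime powers $m$.
Let $\mc M_f\subset\mc D_f$ be the set of admissible operators. The
identity $C_a(D'D)=D'(C_aD)+(C_{f(a)}D')D$ gives
\begin{equation}\label{eq:compose}
 \mc M_g\circ\mc M_f\subset\mc M_{gf}.
\end{equation}

For $y=(y_1,\ldots,y_d)$, define
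\[
 E_m(\xi;y)=\exp\sum_{i=1}^d\sum_{j\ge1}
 \frac{(1-q)^{mj}\,y_i^j\,\xi_i^{mj}}{mj\,(1-q^{mj})}.
\]
The logarithm of $E_m(\xi;t^m)$ is the average of $\log E(\zeta\xi t)$
over the $m$th roots of unity $\zeta$. The terms of \eqref{eq:E} with
$m\nmid k$ are regular at $m$. Therefore
\begin{equation}\label{eq:average}
 E(\xi t)/E_m(\xi;t^m)\ \text{ and its inverse are regular at }m .
\end{equation}

\begin{thm}[Poles of an admissible operator]\label{thm:poles}
An operator $D\in\mc D_f$ is $m$-admissible if and only if
\[
 \boxed{\quad
 G_D(\xi)\big/E_m\bigl(\xi;\phi^r(f(T))\bigr)
 \ \text{ is regular at }m.\quad}
\]
\end{thm}

\begin{rem}
In one variable put $\lambda=(1-q)\xi$. As $q\to1$ with $\lambda$
fixed, $(1-q)\log E(\xi t)$ tends to $\Li_2(\lambda t)$. As
$q\to\zeta_m$, the series $(1-q^{m^2})\log E_m(\xi;y)$ tends to
$\Li_2(\lambda^my)$. So the theorem asks that the singularity at
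$\zeta_m$ be obtained from the one at $1$ by
$(\lambda,T',q)\mapsto(\lambda^m,T'^m,q^{m^2})$. This is the
substitution that relates the qKZ limits in \cite[Section~7]{V26}.
\end{rem}

\begin{cor}\label{cor:free}
If $u\in\mc M_f$ and $u\equiv f\bmod h$, then $\mc M_f=\mc M(u)$. If
$f$ is monomial, one can take $u=f$. In particular
$\mc M_{\id}=\mc A$ when the two framings coincide.
\end{cor}

\begin{proof}
The regular series $G_u/E_m$ has the unit $u(1)$ as its constant term,
so its inverse is regular. Apply Theorem~\ref{thm:poles} and
Lemma~\ref{lem:regular}. For monomial $f$ we have
$\phi^r(f(T_i))=f(T_i)^m$, so $f$ is admissible by \eqref{eq:average}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poles}}

\subsubsection{Newton interpolation}

\begin{lem}\label{lem:newton}
Let $y_1,\ldots,y_d\in\hR'$, let $\ell:A'[X_1,\ldots,X_d]\to A'$ be
$A'$-linear, and put $I=(\Phi_m,X_1^m-y_1,\ldots,X_d^m-y_d)$. Then
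$\ell(I^k)\subset\Phi_m^kA'$ for all $k$ if and only if
$\ell(E(\xi X))/E_m(\xi;y)$ is regular at $m$.
\end{lem}

\begin{proof}
Neither condition changes under the finite free extension that adjoins
elements $t_i$ with $t_i^m=y_i$. The polynomials
\[
 N_\al=\prod_{i=1}^d\prod_{j=0}^{\al_i-1}(X_i-q^jt_i)
\]
form a basis, and the $q$-binomial theorem gives
\[
 E(\xi X)=E(\xi t)\sum_\al N_\al\frac{\xi^\al}{[\al]!}.
\]
By \eqref{eq:average}, the second condition says that
$\Phi_m^{\lfloor\al/m\rfloor}$ divides $\ell(N_\al)$ for all $\al$.
Let $F^k$ be the span of the elements $\Phi_m^jN_\al$ with $j\ge0$ and
$j+\lfloor\al/m\rfloor\ge k$. It is enough to prove that $F^k=I^k$.

A product of $m$ consecutive factors $X_i-q^jt_i$ is congruent to
$X_i^m-y_i$ modulo $\Phi_m$. This gives $F^k\subset I^k$. It also shows
that $(X_i^m-y_i)N_\al-N_{\al+me_i}$ is a multiple of $\Phi_mN_\al$.
Every multiple of $N_\al$ is a combination of the $N_\beta$ with
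$\beta\ge\al$. Hence $IF^k\subset F^{k+1}$, and $I^k\subset F^k$.
\end{proof}

\subsubsection{Reduction to the coordinates}

\begin{lem}\label{lem:coordinates}
Write $C_T^\kappa=\prod_iC_{T_i}^{\kappa_i}$. If
$(C_T^\kappa D)(T^n)\in\Phi_m^{|\kappa|}A'$ for all multi-indices
$\kappa,n$, then $D$ is $m$-admissible.
\end{lem}

\begin{proof}
The operator $C_T^\kappa D$ is an $h$-adically convergent sum
$\sum a_\al f\partial^{[\al]}$ with $a_\al\in A'$. By
\eqref{eq:coeff} all $a_\al$, and hence all its values, lie in
$\Phi_m^{|\kappa|}A'$.

Let $R'\ox R$ act on operators by
$(b\ox a)D=\phi^r(b)\circ D\circ\phi^r(a)$. Let $J$ be the ideal
generated by the elements $1\ox a-f(a)\ox1$, which act as $C_a$. Let
$J_0$ be generated by those with $a=T_i$. Since
$J/J^2=R'\ox_R\Omega^1_R$ is generated by the $\mathrm dT_i$, we have
$J=J_0+J^2$. Consequently
\begin{equation}\label{eq:J}
 J^k\subset J_0^k+J^N\qquad\text{for all }k,N .
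\end{equation}
We have seen that the operators in $J_0^kD$ take values in
$\Phi_m^kA'$.

Put $b=\phi^r(a)$. Then $C_a$ is the sum of the operation
$D\mapsto Db-f(b)D$, which lowers the order, and multiplication by
$f(b)-\phi^r(f(a))\in p\hR'$. Modulo $h^n$ the operator $D$ has some
finite order $e$. Hence $J^{e+n}D$ takes values in $(p^n,h^n)A'$. As
$\Phi_m^kA'$ is closed, \eqref{eq:J} proves the admissibility
condition for $a_1,\ldots,a_k\in R$. It extends to $\hR$ by
continuity.
\end{proof}

\subsubsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
Put $y_i=\phi^r(f(T_i))$ and $\ell(X^n)=D(T^n)$. Then
$\ell(E(\xi X))=G_D$ and
$(C_T^\kappa D)(T^n)=\ell\bigl((X^m-y)^\kappa X^n\bigr)$. By
Lemma~\ref{lem:coordinates}, $D$ is $m$-admissible exactly when the
first condition of Lemma~\ref{lem:newton} holds.
\end{proof}

\section{Deformed exponential series}\label{sec:exp}

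\subsection{The existence theorem}

In the next theorem and its proof, $\xi$ is a single variable.

\begin{thm}\label{thm:exp}
Let $R$ be a framed algebra and $t\in R$. There is a series
$G=\sum_ng_n\xi^n/[n]!$ with the following properties.
\begin{enumerate}
\item[(a)] $G=\si E(\xi t)$ with $\si\in1+hR_\Q[\xi][[h]]$.
\item[(b)] $g_n\in R[[h]]$ for all $n$.
\item[(c)] $G/E_m(\xi;\phi^r(t))$ is regular at $m$ for every odd
prime power $m=p^r$.
\item[(d)] $(\nabla_\xi G)/G$ and all $(\nabla_iG)/G$ are regular at
every prime power.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:u}
Let $f:R\to R'$ be a homomorphism of framed algebras, and let $G_i$ be
the series of Theorem~\ref{thm:exp} for $f(T_i)\in R'$. There is
$u\in\mc D_f$ with $u\equiv f\bmod h$ and $G_u=\prod_iG_i(\xi_i)$. If
$2$ is invertible in $R'$, then $u$ is admissible.
\end{cor}

\begin{proof}
Write $\prod_i\si_i(\xi_i)=\sum b_\al\xi^\al$ and put
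$u=\sum b_\al f\nabla^\al$. It has the stated generating series. By
(a), $u\equiv f\bmod h$, and its coefficient at each power of $h$ is a
differential operator $R\to R'_\Q$ of finite order. By (b) and
\eqref{eq:coeff}, $u\in\mc D_f$. The last assertion follows from (c)
and Theorem~\ref{thm:poles}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}

\subsubsection{Interpolation at roots of unity}

\begin{lem}\label{lem:interp}
Let $a_1,\ldots,a_s\in\hR$ satisfy $a_r\equiv a_{r+1}\bmod p^{s-r}$
for $r<s$. Then
\[
 Y=a_s+\sum_{r=1}^{s-1}\frac{a_r-a_{r+1}}{p^{s-r}}\,
 \frac{q^{p^s}-1}{q^{p^r}-1}\in\hR[q]
\]
satisfies $Y\equiv a_r\bmod\Phi_{p^r}$ for $1\le r\le s$.
\end{lem}

\begin{proof}
At a root of unity of order $p^\rho$, $\rho\le s$, the last fraction
equals $p^{s-r}$ if $r\ge\rho$ and vanishes otherwise. The sum
telescopes.
\end{proof}

\subsubsection{The series at one prime}

Fix $p$ and write $k=p^sj$ with $p\nmid j$. We define $V_k\in hA$ and
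put
\[
 G_p=\exp\sum_{k\ge1}\frac{V_k\,\xi^k}{k(1-q^k)},\qquad
 \si_p=G_p/E(\xi t).
\]
For $s=0$ let $V_k=(1-q)^kt^k$. For $s\ge1$ let
\begin{equation}\label{eq:V}
 V_k=\phi(V_{k/p})+\bigl((1-q)^k-(1-q^p)^{k/p}\bigr)Y_k,
\end{equation}
where $Y_k$ is chosen as follows.

If $p$ is odd, $Y_k$ is the polynomial of Lemma~\ref{lem:interp} for
$a_r=\phi^r(t)^{k/p^r}$. The required congruences follow by raising
$t^p\equiv\phi(t)\bmod p$ to the power $k/p^{r+1}$. We claim that
\begin{equation}\label{eq:Vvalues}
 V_k\equiv(1-q)^k\phi^r(t)^{k/p^r}\mod\Phi_{p^r},\qquad 1\le r\le s .
\end{equation}
By \eqref{eq:V}, it suffices to check that
$\phi(V_{k/p})\equiv(1-q^p)^{k/p}a_r$. For $r=1$ both sides are
divisible by $1-q^p$. For $r\ge2$ this follows by induction on $s$,
because $\phi(\Phi_{p^{r-1}})=\Phi_{p^r}$.

If $p=2$, we take $Y_k=\phi^s(t)^j$. Then
$V_k=(1-q)^k\phi^s(t)^j$.

\begin{lem}\label{lem:local}
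The coefficient of $\xi^n/[n]!$ in $G_p$ lies in $A$. The series $G_p$
has property \textup{(d)} at all powers of $p$, and property
\textup{(c)} there if $p$ is odd.
\end{lem}

\begin{proof}
By \eqref{eq:V}, $V_k\equiv\phi(V_{k/p})\bmod p^s$. Dwork's lemma
\cite[Lemma~1.1]{H15} says that these congruences imply
$\exp(-\sum V_k\xi^k/k)\in A[[\xi]]$. This exponential equals
$G_p(q\xi)/G_p(\xi)$ and is $1$ modulo $h\xi$. Hence
$\nabla_\xi G_p\in A[[\xi]]\,G_p$. By \eqref{eq:leibniz} the same is
true for $\nabla_\xi^nG_p$, and evaluation at $\xi=0$ gives the first
assertion.

Let $m=p^r$. By (U), $\gm_i\circ\phi^r\equiv\phi^r\bmod\Phi_m$ on
$\hR$. Since $hT_i$ is a nonzerodivisor on $A/\Phi_mA$, the operator
$\nabla_i$ maps $\phi^r(\hR)$ into $\Phi_mA$. If $m\mid k$, then
$V_k\in(1-q)^k\phi^r(\hR)+\Phi_mA$, so $\nabla_iV_k\in\Phi_mA$. Thus
$(\gm_i-1)\log G_p$ is $hT_i$ times a regular series, and
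$(\nabla_iG_p)/G_p$ is regular. Finally, (c) follows from
\eqref{eq:Vvalues}, because $1-q^k$ has simple roots.
\end{proof}

Let $O_p$ be the $p$-adic completion of $R[\xi]$, and put
$K_p=O_p[1/p]$.

\begin{lem}[Convergence]\label{lem:conv}
We have $\si_p\in1+h^{p-1}K_p[[h]]$.
\end{lem}

\begin{proof}
For $p=2$, the coefficient of $\xi^k$ in $\log\si_2$ vanishes for
$k=1$ and is divisible by $h^{k-1}$. This proves the assertion.

Let $p$ be odd. Put $\phi(\xi)=\xi^p$ and
$B=\log\si_p-p^{-1}\phi(\log\si_p)$. By \eqref{eq:V},
\[
 B=\sum_{p\mid k}
 \frac{(1-q)^k(Y_k-t^k)-(1-q^p)^{k/p}\bigl(Y_k-\phi(t)^{k/p}\bigr)}
      {k(1-q^k)}\,\xi^k .
\]
If $p^2\nmid k$, the second term of the numerator is zero. So the
numerator is always divisible by $h^{\max(p,k/p)}$, and
$B\in h^{p-1}\hR[1/p][\xi][[h]]$. We have
\begin{equation}\label{eq:sum}
 \log\si_p=\sum_{r\ge0}p^{-r}\phi^r(B).
\end{equation}
Fix $n$ and work modulo $h^n$. Since $p\ge3$, we have
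$B\in p^{-c}h^2\hR[\xi,h]$ for some $c$. Also $\phi^r(h)=q^{p^r}-1$ is
divisible by $p^{r-c'}$, with $c'$ depending only on $n$. Hence the
$r$th term of \eqref{eq:sum} lies in $p^{r-c-2c'}\hR[\xi,h]$, and the
sum converges in $K_p[h]/h^n$. Thus $\log\si_p\in h^{p-1}K_p[[h]]$.
\end{proof}

\subsubsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
We construct $\si\in1+hR_\Q[\xi][[h]]$ such that
\begin{equation}\label{eq:glue}
 \si/\si_p\in1+hO_p[[h]]\qquad\text{for all }p .
\end{equation}
Start with $\si^{(1)}=1$. Suppose that the polynomial
$\si^{(n)}\in R_\Q[\xi,h]$ satisfies \eqref{eq:glue} modulo $h^n$, and
let $x_p\in K_p$ be the coefficient of $h^n$ in $\si^{(n)}/\si_p$. By
Lemma~\ref{lem:conv}, $x_p\in O_p$ for almost all $p$. Since
$R_\Q[\xi]/R[\xi]=\bigoplus_pK_p/O_p$, there is $x\in R_\Q[\xi]$ with
$x-x_p\in O_p$ for all $p$. Put $\si^{(n+1)}=\si^{(n)}-xh^n$, and let
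$\si$ be the limit.

The series $G=\si E(\xi t)$ satisfies (a). For each $p$ it is the
product of $G_p$ and a unit of $A[[\xi]]$. Such a factor preserves the
assertions of Lemma~\ref{lem:local}. This gives (c) and (d), and shows
that $g_n\in R_\Q[[h]]$ is integral at every prime, which is (b).
\end{proof}

\begin{example}
The first correction at $p$ is
\[
 \si_p=1+\frac{(1-q)^{p-1}}{[p]}\,\frac{\phi(t)-t^p}{p}\,\xi^p
 +O(\xi^{p+1}).
\]
It measures the failure of $t$ to commute with the power map.
\end{example}

\section{Independence of coordinates}\label{sec:indep}

\subsection{Canonical pullbacks over \texorpdfstring{$\Z[1/2]$}{Z[1/2]}}

\begin{thm}\label{thm:main}
For every homomorphism $f:R\to R'$ of framed $\Z[1/2]$-algebras, the
formula
\[
 \boxed{\quad f^*M=\varprojlim_n\ \mc M_f\ox_{\mc A}M/h^nM\quad}
\]
defines an exact $\La$-linear tensor functor
$\qC(R,T)\to\qC(R',T')$. These functors have the following properties.
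\begin{enumerate}
\item[(i)] Modulo $h$, $f^*$ is the pullback of connections.
\item[(ii)] Composition of operators gives associative isomorphisms of
tensor functors $g^*f^*\simeq(gf)^*$.
\item[(iii)] If $f$ is monomial, $f^*$ is the monomial pullback.
\end{enumerate}
In particular, for any two framings $T,T'$ of $R$, the identity map of
$R$ gives a tensor equivalence $\qC(R,T)\simeq\qC(R,T')$, and these
equivalences satisfy the cocycle condition.
\end{thm}

\begin{proof}
We use two standard facts. An $h$-adically complete and
$h$-torsion-free $R'[[h]]$-module is finite projective if its
reduction modulo $h$ is. A map of such modules is bijective if it is
bijective modulo $h$.

By \eqref{eq:compose} and Corollary~\ref{cor:free}, $\mc M_f$ is an
$(\mc A',\mc A)$-bimodule. By Corollaries~\ref{cor:u}
and~\ref{cor:free}, $\mc M_f=\mc M(u)$ for some $u\equiv f\bmod h$.
Hence
\[
 \mc M_f/h\mc M_f=\bigoplus_\al R'f\partial^\al=R'\ox_RD_R,
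\]
which is the bimodule that defines the pullback of connections. The
element $h$ is a nonzerodivisor on $\mc A$ and on $\mc M_f$, and $D_R$
is free over $R$. Therefore
\[
 \Tor_1^{\mc A}(\mc M_f,M/hM)=\Tor_1^{D_R}(R'\ox_RD_R,M/hM)
 =\Tor_1^R(R',M/hM)=0 .
\]
So the modules $N_n=\mc M_f\ox_{\mc A}M/h^nM$ fit into exact sequences
\[
 0\to N_{n-1}\xrightarrow{\ h\ }N_n\to N_1\to0 .
\]
Their limit $f^*M$ is complete and $h$-torsion-free, with reduction
$N_1=R'\ox_RM/hM$. Thus it is a $q$-connection, and (i) holds.
Exactness can be checked modulo $h$.

The map $D'\ox D\ox x\mapsto D'D\ox x$ from $g^*f^*M$ to $(gf)^*M$ is
associative. It is bijective modulo $h$, hence bijective. If $f$ is
monomial, $b\ox x\mapsto bf\ox x$ identifies
$R'[[h]]\ox_{R[[h]]}M$ with $f^*M$ for the same reason. By
\eqref{eq:monomial} this proves (iii).

It remains to give the tensor structure. A tensor product
$R_1\ox R_2$ is framed by the union of the two framings, and
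$q$-connections $M_1,M_2$ have an external product
$M_1\boxtimes M_2$ on it. The generating series of $D_1\ox D_2$ is the
product of those of $D_1$ and $D_2$. So Theorem~\ref{thm:poles} shows
that a tensor product of admissible operators is admissible. We obtain
a map
\[
 f_1^*M_1\boxtimes f_2^*M_2\longrightarrow
 (f_1\ox f_2)^*(M_1\boxtimes M_2),
\]
which is again bijective modulo $h$. The multiplication
$\mu:R\ox R\to R$ is monomial, and $M\ox N=\mu^*(M\boxtimes N)$. Since
$\mu'\circ(f\ox f)=f\circ\mu$, we get
$f^*M\ox f^*N\simeq f^*(M\ox N)$. Likewise $f^*\mc O\simeq\mc O$,
because $\mc O$ is the pullback of the unit along $\Z[1/2]\to R$. All
these isomorphisms are induced by compositions and tensor products of
operators. The associativity, symmetry, and interchange laws for these
operations give the coherence axioms and the compatibility with (ii).
\end{proof}

The definition of $f^*$ involves no choices. For a smooth scheme $X$
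over $\Z[1/2]$ we may therefore define $\qC(X)$ as the category of
systems of $q$-connections on the framed affine open subsets of $X$,
compatible under the functors $f^*$. For $X=\operatorname{Spec}R$ it
is equivalent to $\qC(R,T)$ for every framing $T$.

\subsection{Equivalences over \texorpdfstring{$\Z$}{Z}}

\begin{thm}\label{thm:Z}
Let $T,T'$ be two framings of a smooth $\Z$-algebra $R$. There is an
isomorphism of $\La$-algebras $\mc A\simeq\mc A'$ that reduces to the
identity of $D_R$. It induces an equivalence
$\qC(R,T)\simeq\qC(R,T')$ that is the identity modulo $h$, takes
$\mc O$ to $\mc O$, and preserves $q$-de Rham complexes up to
quasi-isomorphism.
\end{thm}

\begin{proof}
Let $u$ be the operator of Corollary~\ref{cor:u} for
$\id:(R,T)\to(R,T')$. It is a unit of the ring $\mc D=\mc D_{\id}$.
Property (d) of Theorem~\ref{thm:exp} passes to products. By
\eqref{eq:rules} and Lemma~\ref{lem:regular}, the operators
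$\nabla'_ju$ and $uT_i$ therefore lie in $\mc M(u)$. Hence $\mc M(u)$
is a left $\mc A'$-module. The inclusion $\mc A'u\subset\mc M(u)$ is
surjective modulo $h$, so it is an equality. Thus $uT_iu^{-1}$ and
$u\nabla_iu^{-1}$ belong to $\mc A'$.

We show by induction on $n$ that $uau^{-1}\in\mc A'+h^n\mc D$ for all
$a\in R$. This is clear for $n=1$. Given it for $n$, write
$uau^{-1}=x_a+h^nD_a$ with $x_a\in\mc A'$. Since
$\mc A'\cap h^n\mc D=h^n\mc A'$, the class of $D_a\bmod h$ in the
$R$-bimodule $\mc N=\Diff_{\id}/D_R$ is well defined. It is a
derivation of $R$ into $\mc N$ that vanishes on the $T_i$. In the
notation of \eqref{eq:J}, it corresponds to an $R\ox R$-linear map
$J\to\mc N$ that vanishes on $J_0$. The ideal $J$ is finitely
generated, and every element of $\mc N$ is killed by a power of $J$.
So the map vanishes on a power of $J$, and by \eqref{eq:J} it is zero.
This completes the induction.

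Since $\mc A'$ is closed, $u\mc Au^{-1}\subset\mc A'$. This inclusion
is the identity modulo $h$, hence an equality. Transport of module
structures preserves finite projectivity by the first fact in the
preceding proof, and $u$ itself identifies the two trivial
connections. Finally, the Koszul complex of right multiplication by
$\nabla_1,\ldots,\nabla_d$ on $\mc A$ resolves $\mc O$, because it
does so modulo $h$. Hence the $q$-de Rham complex of $M$ computes
$\operatorname{RHom}_{\mc A}(\mc O,M)$.
\end{proof}

\section{The obstruction at the prime 2}\label{sec:two}

\subsection{Failure of functoriality over \texorpdfstring{$\Z$}{Z}}

\begin{thm}\label{thm:two}
Consider the rings $\Z[T_1,\ldots,T_d]$ with their standard framings.
It is impossible to attach an exact $\La$-linear tensor functor $f^*$
to every homomorphism $f$ between them in such a way that
$g^*f^*\simeq(gf)^*$ and $f^*$ is isomorphic to the monomial pullback
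for monomial $f$.
\end{thm}

We assume that such functors exist, determine the $m$-step transports
of the pullback of the $q$-exponential under addition, and show that
no $q$-connection has these transports.

\subsection{Proof of Theorem \ref{thm:two}}

Fix $m=2^r>1$, and put $\Phi=\Phi_m$ and $Z_i=T_i^m$. A bar denotes
reduction modulo $\Phi$, and $\zeta$ is the image of $q$. Thus
$\ov{\mc O}=\Z_2[\zeta]\langle T\rangle$ is the ring of restricted
power series. Its elements killed by all $\nabla_i$ form the subring
$\Z_2[\zeta]\langle Z\rangle$. A map is \emph{horizontal} if it is
linear and commutes with the $\nabla_i$.

\subsubsection{The power map}

Let $F$ be one of our functors and $\al:\ov M\to\ov N$ a horizontal
map. Put
\[
 P_\al=\{(x,y)\in M\oplus N:\ \al(\ov x)=\ov y\}.
\]
This is an extension of $M$ by $N$, embedded by $y\mapsto(0,\Phi y)$,
so it is a $q$-connection. The projection $P_\al\to N$ restricts to
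multiplication by $\Phi$ on $N$. Applying $F$ and reducing, we get a
horizontal map $F(\al):\ov{FM}\to\ov{FN}$, and
$F(P_\al)=P_{F(\al)}$ as extensions.

Suppose that $\pi:Q\to M$ is a surjection of $q$-connections and
$\beta:Q\to N$ lifts $\al\ov\pi$. Then $(\pi,\beta)$ factors through
$P_\al$, so $F(\beta)$ lifts $F(\al)\ov{F(\pi)}$. This property
determines $F(\al)$. Using fiber products and tensor products of such
$Q$, we see that $\al\mapsto F(\al)$ is $\La$-linear and respects
compositions, tensor products, and composition of functors.

For $M=N=\mc O$, the functor $f^*$ thus gives a homomorphism
$\theta_f$ between the $\Z_2[\zeta]$-algebras
$\Z_2[\zeta]\langle Z\rangle$. We have
$\theta_{gf}=\theta_g\theta_f$. For monomial $f$, the map $\theta_f$
is the same monomial substitution in the variables $Z_i$. From now on,
$F$ and $\theta$ refer to the homomorphism
$\Z[T]\to\Z[T_1,T_2]$, $T\mapsto T_1+T_2$.

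\begin{lem}\label{lem:theta}
We have $\theta(Z)=Z_1+Z_2$.
\end{lem}

\begin{proof}
Put $a(Z_1,Z_2)=\theta(Z)$. Composing with the monomial maps that send
one variable to zero gives $a(Z,0)=a(0,Z)=Z$. Let
$g:\Z[T_0,T]\to\Z[T_0,T_1,T_2]$ fix $T_0$ and send $T$ to $T_1+T_2$.
Composing with inclusions of variables gives $\theta_g(Z_0)=Z_0$ and
$\theta_g(Z)=a(Z_1,Z_2)$. The identity $g(T_0T)=T_0T_1+T_0T_2$ now
gives $Z_0\,a(Z_1,Z_2)=a(Z_0Z_1,Z_0Z_2)$. So $a$ is a linear form.
\end{proof}

\subsubsection{The \texorpdfstring{$m$}{m}-step transport}

Let $K_i(M)$ be the operator $\gm_i^m$ on $\ov M$; in one variable we
write $K(M)$. It is horizontal, commutes with horizontal maps, and is
multiplicative on tensor products. In rank one it is a scalar
congruent to $1$ modulo $\zeta-1$, so its logarithm converges in
$\ov{\mc O}[1/2]$. The functor $F$ preserves invertible objects, hence
rank one.

\begin{lem}\label{lem:transport}
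For every $q$-connection $L$ of rank one over $\Z[T]$,
\[
 \boxed{\quad(Z_1+Z_2)\log K_1(FL)=Z_1\,\theta\bigl(\log K(L)\bigr).\quad}
\]
\end{lem}

\begin{proof}
For any $M$ consider the natural endomorphism of $\ov{FM}$
\[
 \om_M=(Z_1+Z_2)\bigl(K_1(FM)-1\bigr)-Z_1\,F\bigl(K(M)-1\bigr).
\]

\emph{1. Extensions of the trivial connection.}
For $a\in\Z[T][[h]]$, let $U_a$ have a basis $e_0,e_1$ with
$\nabla e_0=ae_1$ and $\nabla e_1=0$. Since $\om_{\mc O}=0$, the
endomorphism $\om_{U_a}$ is given by a scalar $\om(a)$, acting from
the quotient to the subobject. By naturality it depends $\La$-linearly
on the extension class $a\bmod\nabla(\Z[T][[h]])$. We claim that
$\om(a)=0$. By $\La$-linearity and $h$-adic separatedness, it suffices
to take $a=T^{n-1}$.

If $m\nmid n$, the class is killed by $[n]$, which is nonzero at
$\zeta$. If $m\mid n$, let $\al=Z^j$ with $j=n/m$. Then $P_\al$ has
the basis $(1,T^n),(0,\Phi)$ and the class $([n]/\Phi)T^{n-1}$, where
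$[n]/\Phi$ is nonzero at $\zeta$. Let $c$ be the value of
$(q^{m^2}-1)/\Phi$ at $\zeta$. Since $\gm^m(Z)=q^{m^2}Z$, the operator
$K(P_\al)-1$ is given by the scalar $cjZ^j$. By Lemma~\ref{lem:theta},
$F(P_\al)=P_{(Z_1+Z_2)^j}$, so $K_1(FP_\al)-1$ is given by
$cjZ_1(Z_1+Z_2)^{j-1}$. Hence $\om_{P_\al}=0$, and the claim follows.

\emph{2. Connections close to the trivial one.}
Let $L_a$ have a basis $e$ with $\nabla e=ae$, and let $N\ge2$ be a
power of $2$. Let $M=\mc O[x]/(x^2(x-N))\cdot e$, with $\nabla$
commuting with $x$ and $\nabla e=xae$. Its quotients by $x$, $x^2$,
and $x-N$ are $\mc O$, $U_a$, and $L_{Na}$. The exact functor $F$
commutes with these quotients. By Nakayama's lemma $\ov{FM}$ is cyclic
over $\ov{\mc O}[x]/(x^2(x-N))$. It has rank three over $\ov{\mc O}$,
so it is free of rank one over that ring.

A natural endomorphism therefore acts on $\ov{FM}$ by a polynomial
$w(x)$, and on $\ov{FL_{Na}}$ by $w(N)$. For $K_1(FM)-1$ and
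$F(K(M)-1)$, the polynomial is divisible by $x$. For $\om_M$ it is
divisible by $x^2$, by the first step. Let $\chi(L)$ be the difference
of the two sides in the lemma. As $\log(1+Nw)\equiv Nw\bmod N^2/2$, we
obtain $\chi(L_{Na})\in(N^2/2)\,\ov{\mc O}$.

\emph{3. The general case.}
Every $L$ is of the form $L_a$. The function $\chi$ is additive and
depends only on $\ov L$. We have $L_a^{\ox2^k}=L_{a_k}$, where
$1+hTa_k=(1+hTa)^{2^k}$. Since $h$ is topologically nilpotent in
$\Z_2[\zeta]$, the binomial formula shows that $2^{k-b}$ divides
$\ov{a_k}$, with $b$ independent of $k$. By the second step,
$2^k\chi(L)\in2^{2k-2b-1}\ov{\mc O}$ for all large $k$. Hence
$\chi(L)=0$.
\end{proof}

\subsubsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $L=L_1$, the equation $\nabla e=e$. Then
\[
 K(L)=\prod_{j=0}^{m-1}\bigl(1-(1-\zeta)\zeta^jT\bigr)=1-(1-\zeta)^mZ .
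\]
The module $FL$ is free, since $\Z[T_1,T_2]$ is factorial. Choose a
basis $e'$ and write $\gm_1e'=Pe'$, where
$P\in1+hT_1\Z[T_1,T_2][[h]]$. For $n=1,2,4,\ldots$, let $-c_n$ be the
coefficient of $(T_1T_2)^n$ in $\log P$. It lies in $h\La\ox\Q$.
Modulo $h^3$ the series $\log P$ is a polynomial in $T_1,T_2$. Hence
\begin{equation}\label{eq:finite}
 c_n\equiv0\bmod h^3\qquad\text{for all large }n .
\end{equation}

We have $K_1(FL)=\prod_{j=0}^{m-1}P(\zeta^jT_1,T_2)$, and
Lemma~\ref{lem:transport} gives
\[
 \log K_1(FL)=-\sum_{j\ge1}\frac{(1-\zeta)^{mj}}{j}Z_1(Z_1+Z_2)^{j-1}.
\]
For $m\mid n$, comparison of the coefficients of $(T_1T_2)^n$ yields
\begin{equation}\label{eq:cn}
 c_n(\zeta)=\frac{(1-\zeta)^{2n}}{4n}\binom{2n/m}{n/m}.
\end{equation}
This holds for every root of unity $\zeta\ne1$ of order $m$ dividing
$n$.

Since $P^2\equiv\phi(P)\bmod2$, the series
$\log P-\frac12\phi(\log P)$ has coefficients in $\Z_2[[h]]$. Thus
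$c_1\in h\Z_2[[h]]$, and
$X_n=c_n-\frac12\phi(c_{n/2})\in h\Z_2[[h]]$ for $n\ge2$. Put
\[
 \rho_n=\frac{(1-q)^{2n}-(1-q^2)^n}{2n}\in h^n\Z[q].
\]
By \eqref{eq:cn}, and by $c_{n/2}(1)=0$ when $m=2$,
\[
 X_n(\zeta)=\rho_n(\zeta)\cdot\frac12\binom{2n/m}{n/m}.
\]
For a power $N\ge2$ of $2$, the congruence
$(1+x)^{2N}\equiv(1+x^2)^N\bmod2N$ gives
$\frac12\binom{2N}N\equiv\frac12\binom N{N/2}\bmod N$. So
Lemma~\ref{lem:interp} provides $Y_n\in\Z_2[q]$ with the values
$\frac12\binom{2n/m}{n/m}$, and $Y_2=1$. Then $X_n-\rho_nY_n$ vanishes
at all $n$th roots of unity, including $1$. It is therefore divisible
by $1-q^n$ in $\Z_2[[h]]$. For $z_n=c_n/(1-q^n)\in\Q_2[[h]]$ we obtain
\[
 z_n\equiv\frac12\phi(z_{n/2})+\frac{\rho_nY_n}{1-q^n}\mod\Z_2[[h]].
\]

Let $\beta_n$ be the coefficient of $h$ in $z_n$. We have
$\beta_1\in\Z_2$. As $\phi(h)=2h+h^2$, the coefficient of $h$ in
$\frac12\phi(z_{n/2})$ is $\beta_{n/2}$. The last fraction is $O(h^3)$
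for $n\ge4$, while for $n=2$ it equals
\[
 \frac{qh}{1+q}=\frac h2+O(h^2).
\]
Hence $\beta_n\in\frac12+\Z_2$ for all $n\ge2$. But \eqref{eq:finite}
gives $\beta_n=0$ for large $n$. This contradiction proves the
theorem.
\end{proof}

\end{document}
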